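\documentclass[12pt]{amsart}
\usepackage{amsmath, amsthm, amsfonts, amssymb}
\usepackage{hyperref}
\usepackage{fullpage}

\def\bB{\mathbb{B}}
\def\bD{\mathbb{D}}
\def\bH{\mathbb{H}}
\def\bP{\mathbb{P}}
\def\bR{\mathbb{R}}
\def\bZ{\mathbb{Z}}
\def\bC{\mathbb{C}}
\def\cA{\mathcal{A}}
\def\cT{\mathcal{T}}
\def\PSL{{\rm PSL}}
\def\bs{\bigskip}
\def\ms{\medskip}
\def\ni{\noindent}

\newtheorem{theo}{Theorem}
\newtheorem{coro}{Corollary}
\newtheorem{lemm}{Lemma}
\newtheorem{rem}{Remark}
\newtheorem{ques}{Question}
\newtheorem{prop}{Proposition}
\newtheorem*{main}{Main Theorem}

\begin{document}

\title{Fibrations of minimal genus on complex two-ball quotients}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We classify the fibrations of smallest genus on smooth compact quotients of the complex two-ball. This genus is four, and up to \'etale base change there is only one such fibration, with fibres $y^5=x(x-1)(x-\lambda)$. In any genus, we show that a semistable fibration on a ball quotient has totally geodesic singular fibres exactly when it comes from a Teichm\"uller curve, and that this happens in at most six commensurability classes.
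\end{abstract}

\maketitle

\tableofcontents

\section{Introduction}\label{Sec1}

\ni{\bf 1.1} By a ball quotient we mean a compact complex surface $X=\bB^2/\Gamma$, where $\Gamma$ is a torsion-free lattice in ${\rm PU}(2,1)$. By the work of Yau and Miyaoka, these are the surfaces of general type with $c_1^2=3c_2$. Several of the best understood examples are fibred over a curve. Livn\'e's surfaces \cite{Liv} are fibred over modular curves, and the Albanese fibration of the Cartwright--Steger surface has genus $19$ \cite{CKY}. On the other hand, a fibration on a ball quotient always has singular fibres, by Liu \cite{Liu} and Koziarz--Mok \cite{KM}.

The smallest fibre genus found so far is four. It occurs on three free quotients of the surface that Hirzebruch \cite{Hi} attached to the complete quadrilateral. They were studied by Ishida \cite{I}, Bauer--Catanese \cite{BC} and Catanese--Dettweiler \cite{CD}. Each is fibred over a curve of genus two with three singular fibres, and we call these the \emph{Bauer--Catanese fibrations}. Recently Baykur, Stipsicz and Szab\'o \cite{BSS} computed their monodromy and that of their twists by characters of order five, which form $65$ isomorphism classes. They also began the study of arbitrary holomorphic Lefschetz fibrations of genus four on ball quotients, and showed that the handle monodromies are always pseudo-Anosov.

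\ms

\ni{\bf 1.2} These results lead to the following classification problem.

\begin{ques}\label{Q}
Which ball quotients carry a fibration of genus at most four, and what are these fibrations?
\end{ques}

To our knowledge, it was not known whether such a surface must be arithmetic, whether the base can be rational or elliptic, or whether there can be a multiple fibre or an irreducible singular fibre. We answer Question \ref{Q} with no assumption on the lattice or on the fibres.

\begin{main}
Let $f:X\to B$ be a fibration of genus $g\le4$ on a ball quotient, and let $b$ be the genus of $B$. Then $g=4$, $b\ge2$, and the following hold.
\begin{enumerate}
\item Every smooth fibre is the smooth model of a curve $y^5=x(x-1)(x-\lambda)$.
\item There is no multiple fibre. There are $3(b-1)$ singular fibres, each the union of two totally geodesic curves of genus two meeting in one node. Hence $c_2(X)=15(b-1)$ and $K_X^2=45(b-1)$.
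\item The fibration $f$ and any given Bauer--Catanese fibration become isomorphic after finite \'etale base changes.
\end{enumerate}
\end{main}

Conversely, a fibration with property (3) has genus four and its total space is a ball quotient. The lattice of Hirzebruch's surface is commensurable with the arithmetic Deligne--Mostow lattice with five weights equal to $2/5$, see \cite{YY,DM}. This gives the following.

\begin{coro}
The ball quotients with a fibration of genus four are arithmetic and lie in one commensurability class. The number of critical points of such a fibration is a positive multiple of three, and all its vanishing cycles are separating.
\end{coro}

\begin{rem}
The inequality $g\ge4$ is the easy part of the statement. It follows from the Schwarz lemma and \cite{Liu,KM}, and we reprove it along the way. What is new is the classification for $g=4$.
\end{rem}

\ms

\ni{\bf 1.3} In genus four the singular fibres are forced to be totally geodesic. Most of our argument uses only this property and works in any genus. The inflection points of the fibres, taken in the projective structure of the ball, form a divisor. We show that its horizontal components realize equality in the Schwarz lemma. The quadratic differentials that it defines on the fibres then generate a Teichm\"uller curve.

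Call $f$ \emph{semistable} if all its fibres are reduced with at most nodes, and let $B^\circ\subset B$ be its set of regular values. Following Freedman and Lucas \cite{FL}, we call $f$ a \emph{Veech fibration} if the universal cover of $B^\circ$ maps isomorphically onto a Teichm\"uller disc. We allow discs of quadratic differentials that are not squares.

\begin{theo}\label{A}
Let $f:X\to B$ be a semistable fibration of genus $g$ on a ball quotient, with $s$ singular fibres and base of genus $b$. Then
$$c_2(X)\le (g-1)\Big(4(b-1)+\frac s3\Big),$$
and the following are equivalent:
\begin{enumerate}
\item[$(a)$] equality holds;
\item[$(b)$] every component of every singular fibre is totally geodesic;
\item[$(c)$] $f$ is a Veech fibration.
\end{enumerate}
\end{theo}

The Veech fibrations of general type computed in \cite{FL} satisfy $c_1^2<3c_2$. The next result describes, up to commensurability, the semistable ones whose total space is a ball quotient.

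\begin{theo}\label{B}
Suppose that the equivalent conditions of Theorem \ref{A} hold. Then $b\ge2$, and $m=s/(b-1)$ is a positive integer dividing $12$. Two such surfaces with the same $m$ have a common finite \'etale cover. If $m\ne1$, then $X$ is commensurable with the surface in Table \ref{Tab}.
\end{theo}

\begin{table}[ht]
\caption{The possible values of $m$}\label{Tab}
\begin{tabular}{|c|c|l|}\hline
$m$ & $k=6+12/m$ & surface\\ \hline\hline
$1$ & $18$ & see Section \ref{Sec7}\\ \hline
$2$ & $12$ & Livn\'e, $(N,d)=(12,2)$\\ \hline
$3$ & $10$ & Bauer--Catanese\\ \hline
$4$ & $9$ & Livn\'e, $(N,d)=(9,3)$\\ \hline
$6$ & $8$ & Livn\'e, $(N,d)=(8,4)$\\ \hline
$12$ & $7$ & Livn\'e, $(N,d)=(7,7)$\\ \hline
\end{tabular}
\end{table}

Here Livn\'e's surface of type $(N,d)$ is the cyclic cover of degree $d$ of the elliptic modular surface of level $N$, branched along the $N^2$ torsion sections.

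Two ingredients of the proof have close precedents. The semipositive form in Lemma \ref{nef} is the one used by Koziarz and Mok \cite{KM}. Proposition \ref{teich} is a version for quadratic differentials of M\"oller's characterization of Teichm\"uller curves by a maximal Higgs field \cite{Mo}, and we prove it with the variational estimate for the Hodge norm used by Forni \cite{Fo}.

\ms

\ni{\bf Organization.} Section \ref{Sec2} recalls the Schwarz lemma and describes the fibres in small genus. Section \ref{Sec3} studies the inflection divisor. Theorem \ref{A} is proved in Section \ref{Sec4} and Theorem \ref{B} in Section \ref{Sec5}. In Section \ref{Sec6} we reduce the Main Theorem to a problem on permutations of five or nine letters and solve it by hand. Section \ref{Sec7} lists what remains open.

\ms

\ni{\bf Notation.} A fibration is a surjective morphism with connected fibres onto a smooth curve. We write $F$ for a general fibre, $K$ for $K_X$, and $\equiv$ for numerical equivalence. On the unit disc $\bD$ and the unit ball $\bB^2$ we use the invariant forms
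$$\omega_\bD=-\tfrac{i}{\pi}\partial\bar\partial\log(1-|t|^2),\qquad \omega=-\tfrac{i}{\pi}\partial\bar\partial\log(1-|z|^2-|w|^2).$$
Thus $\omega_\bD$ represents the canonical class of a compact quotient of $\bD$, and $\frac32\omega$ represents $K$. A complex geodesic is the intersection of $\bB^2$ with a complex line. A curve in $X$ is totally geodesic if its preimage in $\bB^2$ is a union of complex geodesics. Such a curve may cross itself.

\bs

\section{Curves and fibres on ball quotients}\label{Sec2}

\ni{\bf 2.1} We need the Schwarz lemma both for maps into the ball and for maps out of it. Both statements are standard.

\begin{lemm}\label{into}
Let $C\subset X$ be an irreducible curve of geometric genus $\tilde g$. Then $\tilde g\ge2$ and $K\cdot C\le3(\tilde g-1)$, with equality if and only if $C$ is totally geodesic. If $C$ is smooth and totally geodesic, then $C^2=-\frac13K\cdot C$.
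\end{lemm}

\ni{\bf Proof.} Since $\bB^2$ is bounded, $\tilde g\ge2$. The normalization of $C$ lifts to a map $\iota:\bD\to\bB^2$, and $\iota^*\omega\le\omega_\bD$. Equality holds everywhere exactly when $\iota$ is an isomorphism onto a complex geodesic. Integration gives $\frac23K\cdot C\le 2\tilde g-2$. The last statement follows by adjunction. \qed

\begin{lemm}\label{outof}
Let $\psi:\bB^2\to\bD$ be holomorphic. The form $\omega-\psi^*\omega_\bD$ is semipositive, and its kernel at each point has dimension at most one. A smooth germ of curve on which it vanishes lies in a complex geodesic.
\end{lemm}

\ni{\bf Proof.} Semipositivity is the Schwarz--Pick lemma. The bound on the kernel holds because $\psi^*\omega_\bD$ has rank at most one. If the form vanishes on a germ, then $\psi$ maps the germ isometrically into $\bD$. So its curvature equals the holomorphic sectional curvature of $\bB^2$, and its second fundamental form vanishes by the Gauss equation. \qed

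\ms

\ni{\bf 2.2} Lemma \ref{into} and adjunction restrict the singularities of a curve of small degree, as in \cite[Lemma 8]{LY}. We apply this to fibres. The equality case in genus four is also used in \cite{BSS}.

\begin{lemm}\label{fibres}
Let $f:X\to B$ be a fibration of genus $g$.
\begin{enumerate}
\item[$(a)$] A reduced nodal fibre has at most $(g-1)/3$ nodes. Equality holds if and only if all its components are totally geodesic.
\item[$(b)$] Suppose that $g\le4$ and that some fibre has singular support. Then $g=4$, and this fibre is reduced and totally geodesic, with one node as its only singularity. If it is reducible, it has two smooth components of genus two.
\end{enumerate}
\end{lemm}

\ni{\bf Proof.} $(a)$ Suppose that the fibre has $\nu$ nodes and components of geometric genera $g_i$. Then $\sum(g_i-1)=g-1-\nu$. By Lemma \ref{into}, $2g-2\le3(g-1-\nu)$, with equality exactly in the stated case.

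$(b)$ A component $C$ of a reducible fibre has $C^2\le-1$ and $p_a(C)\ge2$, so $K\cdot C=2p_a(C)-2-C^2\ge3$. As $K\cdot F\le6$, the fibre is $C_1+C_2$ with $p_a(C_i)=2$ and $C_i^2=-1$, and $g=4$. The $C_i$ are smooth by Lemma \ref{into}, and $C_1\cdot C_2=1$. They are totally geodesic by $(a)$.

Now let the fibre be $nC$, with $C$ irreducible and singular. Then
$$2p_a(C)-2=K\cdot C\le3(\tilde g-1)\le3(p_a(C)-2),$$
so $p_a(C)\ge4$. Since $g-1=n(p_a(C)-1)$, we get $n=1$, $g=4$ and $\tilde g=3$, and $C$ is totally geodesic. Its branches are therefore smooth. As $p_a(C)-\tilde g=1$, its only singularity is a node. \qed

\bs

\section{Existence of totally geodesic multisections}\label{Sec3}

In this section we assume that each fibre of $f$ is either reduced with at most nodes, or a multiple of a smooth curve. This holds if $f$ is semistable, and by Lemma \ref{fibres} it holds if $g\le4$. Let $n_iF_i$ be the multiple fibres. Let $\Sigma\subset B$ be the set of points with a nodal fibre, $s$ its cardinality, and $\delta$ the total number of nodes.

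\ms

\ni{\bf 3.1} Put
$$\beta=2b-2+\sum_i\Big(1-\frac1{n_i}\Big),\qquad L=f^*K_B+\sum_i(n_i-1)F_i,\qquad P=2K-3L.$$
Then $L\equiv\beta F$ and $P\cdot F=4(g-1)$.

\begin{lemm}\label{nef}
We have $c_2(X)=\delta+(2g-2)\beta$ and $P^2=12\delta$. If $\beta\le0$, then $P$ is ample. If $\beta>0$, then $f$ lifts to a holomorphic map $\psi:\bB^2\to\bD$, and $P$ is represented by $3(\omega-\psi^*\omega_\bD)$. In both cases $P$ is nef.
\end{lemm}

\ni{\bf Proof.} The differential of $f$ gives a section of $\Omega^1_X(-L)$ whose zeros are the nodes, all simple. Hence $\delta=c_2(X)-K\cdot L$. Since $K^2=3c_2(X)$ and $L^2=0$, we get $P^2=12(c_2(X)-K\cdot L)=12\delta$.

If $\beta\le0$, then $P$ is the sum of an ample class and a nef class. If $\beta>0$, the orbifold $B$ with cone points of orders $n_i$ is a quotient of $\bD$. Near $F_i$ the map $f$ is locally an $n_i$-th power, so it lifts to $\bB^2$. The form $\psi^*\omega_\bD$ represents $L$, and Lemma \ref{outof} applies. \qed

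\ms

\ni{\bf 3.2} The inflection divisor of a foliation is classical on $\bP^2$, see \cite{Pe}. It makes sense on $X$ because $\Gamma$ acts by projective transformations. Let $(z,w)$ be affine coordinates of this projective structure. Let $\varphi$ be the pull-back of a local coordinate on $B$, or near $F_i$ an $n_i$-th root of it, so that $d\varphi$ generates $L$. Set
$$J=\varphi_{zz}\varphi_w^2-2\varphi_{zw}\varphi_z\varphi_w+\varphi_{ww}\varphi_z^2,\qquad \sigma=J\,\frac{(dz\wedge dw)^2}{(d\varphi)^3}.$$

\begin{lemm}\label{infl}
The expression $\sigma$ is a nonzero global section of $P$. It vanishes on a component of a fibre if and only if that component is totally geodesic.
\end{lemm}

\ni{\bf Proof.} The function $J$ is the Hessian of $\varphi$ evaluated on $v=\varphi_w\partial_z-\varphi_z\partial_w$, and $d\varphi(v)=0$. The flat connections of two projective charts differ by a tensor $(v_1,v_2)\mapsto\theta(v_1)v_2+\theta(v_2)v_1$ for some $1$-form $\theta$. So the restriction of the Hessian to $\ker d\varphi$ does not depend on the chart. Neither does $v\otimes(dz\wedge dw)$. Replacing $\varphi$ by $h(\varphi)$ multiplies $J$ by $h'(\varphi)^3$. Thus $\sigma$ is well defined.

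A smooth piece of a level curve of $\varphi$ lies in $\{J=0\}$ exactly when it lies in a line. A general fibre is not totally geodesic, because $K\cdot F=2(g-1)<3(g-1)$. Hence $\sigma\ne0$. \qed

\begin{prop}\label{key}
Suppose that every nodal fibre is totally geodesic. Then $\beta>0$, $s>0$, and
$${\rm div}(\sigma)=f^*\Sigma+mS,\qquad m=\frac{2s}{\beta},$$
where $S$ is a smooth totally geodesic curve, possibly disconnected, with $S\cdot F=4(g-1)/m$. If $f$ is semistable, then $S\to B$ is \'etale.
\end{prop}

\ni{\bf Proof.} By Lemma \ref{infl}, the divisor $H={\rm div}(\sigma)-f^*\Sigma$ is effective. It is nonzero since $H\cdot F=4(g-1)$. By Lemma \ref{fibres}, $\delta=s(g-1)/3$. Therefore
$$P\cdot H=12\delta-4(g-1)s=0.$$
So $P$ is not ample, and $\beta>0$ by Lemma \ref{nef}. The semipositive form $\omega-\psi^*\omega_\bD$ vanishes on every component of $H$. By Lemma \ref{outof} these components are totally geodesic, and two branches through one point would have the same tangent line, hence would coincide. Thus $S=H_{\rm red}$ is smooth. Since $\psi$ is a local isometry on the preimage of $S$, the map $S\to B$ is finite, and it is \'etale if there is no multiple fibre.

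Let $C$ be a component of $S$, with multiplicity $m_C$ in $H$ and degree $e=C\cdot F>0$. From $P\cdot C=0$ we get $K\cdot C=\frac32\beta e$, and then $C^2=-\frac12\beta e$ by Lemma \ref{into}. The components of $S$ are disjoint, so
$$0=P\cdot C=se-\tfrac12m_C\beta e.$$
Hence $m_C=2s/\beta$ for every $C$. In particular $s>0$. \qed

\begin{coro}\label{ge4}
Every fibration on a ball quotient has genus at least four.
\end{coro}

\ni{\bf Proof.} If $g\le3$, then $s=0$ by Lemma \ref{fibres}. This contradicts Proposition \ref{key}. \qed

\bs

\section{The case of totally geodesic singular fibres}\label{Sec4}

In this section and the next, $f$ is semistable. Thus $\beta=2b-2$ and $B^\circ=B\setminus\Sigma$.

\ms

\ni{\bf 4.1} We first state what we use from Teichm\"uller theory. A nonzero holomorphic quadratic differential $q$ on $F$ defines a flat structure with transition maps $z\mapsto\pm z+c$. A zero of order $m$ is a cone point of angle $(m+2)\pi$. A saddle connection is a straight segment joining two zeros and containing no other zero. Its holonomy is a vector in $\bR^2$, defined up to sign. A cylinder is a maximal annulus of parallel closed geodesics that avoid the zeros.

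Changing the charts by linear maps gives the Teichm\"uller disc of $q$, parametrized by the Beltrami differentials $t\bar q/|q|$, $t\in\bD$. Let $T_{g,n}$ be the Teichm\"uller space with $n$ marked points.

\begin{enumerate}
\item[(T1)] (\cite{Ro,EKK}) If $\Phi:\bD\to T_{g,n}$ is holomorphic, then $\Phi'(t)$ is represented by a Beltrami differential $\mu$ with $\|\mu\|_\infty\le(1-|t|^2)^{-1}$. If at some point there is no representative of smaller norm, then $\Phi$ is an isomorphism onto a Teichm\"uller disc.
\item[(T2)] (\cite{Ve,EG}) A mapping class that preserves the Teichm\"uller disc of $q$ is represented by a unique affine automorphism of $(F,q)$. It acts on the disc through its derivative. The derivatives of all orientation-preserving affine automorphisms form a discrete subgroup of $\PSL_2(\bR)$.
\item[(T3)] (\cite{Ve}) If this subgroup is a lattice, then the directions of saddle connections are exactly the directions fixed by its parabolic elements. In such a direction $F$ decomposes into cylinders, and some power of a parabolic affine automorphism fixing the direction is a product of nonzero powers of the Dehn twists in all these cylinders.
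\end{enumerate}

\ms

\ni{\bf 4.2} Assume condition $(b)$ of Theorem \ref{A}. By Proposition \ref{key}, $\sigma$ is a section of $2K_{X/B}-f^*(K_B+\Sigma)$ with divisor $mS$. Hence a local generator $\xi$ of $K_B(\Sigma)$ gives a family $q(\xi)$ of quadratic differentials on the fibres. They have $n=4(g-1)/m$ zeros of order $m$, which never collide.

\begin{lemm}\label{residue}
Let $\zeta$ be a coordinate centred at a point of $\Sigma$. At every node over this point, $q(d\zeta/\zeta)$ has leading term $-2(dz/z)^2$. Moreover $\int_{F_\zeta}|q(d\zeta/\zeta)|=O(-\log|\zeta|)$ as $\zeta\to0$.
\end{lemm}

\ni{\bf Proof.} The two branches at the node are lines. We may therefore choose the affine coordinates so that $\varphi=\zeta\circ f=zw\,u$ with $u(0,0)=1$. Then $J$ is divisible by $zw$, and its term of lowest order is $-2zw$. So $J/\varphi$ is holomorphic, with value $-2$ at the node. Finally,
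$$q(d\zeta/\zeta)=\frac J\varphi\Big(\frac{dz\wedge dw}{d\zeta}\Big)^2,$$
and the relative form $dz\wedge dw/d\zeta$ has residue $\pm1$ on each branch. The estimate follows by integrating $|dz/z|^2$ over the annuli around the nodes. \qed

\begin{prop}\label{teich}
Let $\bD\to B^\circ$ be the universal cover, and let $\Phi:\bD\to T_{g,n}$ classify the fibres marked by $S$. Then $\Phi$ is an isomorphism onto the Teichm\"uller disc of $q_0$, where $q_t$ is the restriction of $q(dt)$ to the fibre $F_t$. For each $t$, the flat structure of $q_t$ is, up to a scalar, the corresponding linear deformation of that of $q_0$.
\end{prop}

\ni{\bf Proof.} Let $\widehat F_t\to F_t$ be the smooth double cover, possibly disconnected, on which $q_t$ is the square of a holomorphic form $\eta_t$. These covers form a smooth family over $\bD$. The class $[\eta_t]\in H^1(\widehat F_0,\bC)$ is holomorphic in $t$. Write its derivative as $\eta^{1,0}+\eta^{0,1}$ in the Hodge decomposition of $\widehat F_t$.

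Put $h=\|\eta_t\|^2$. The flat hermitian form $i\int\theta\wedge\bar\theta$ is positive on $H^{1,0}$ and negative on $H^{0,1}$. Hence
$$\partial_t\partial_{\bar t}\log h=\frac{h\|\eta^{1,0}\|^2-|\langle\eta^{1,0},\eta_t\rangle|^2}{h^2}-\frac{\|\eta^{0,1}\|^2}{h}\ \ge\ -\frac{\|\eta^{0,1}\|^2}{h}.$$
Let $\mu$ be any representative of $\Phi'(t)$ as in (T1). The branch points of the double cover are marked, so the lift of $\mu$ represents the deformation of $\widehat F_t$. By the usual formula for the variation of periods, $\eta^{0,1}$ is the orthogonal projection of $\mu\eta_t$ to the antiholomorphic forms. Thus
\begin{equation}\label{est}
\|\eta^{0,1}\|\le\|\mu\eta_t\|\le\frac{\|\eta_t\|}{1-|t|^2}.
\end{equation}
It follows that the function
$$U(t)=\log\int_{F_t}|q_t|-\log(1-|t|^2)$$
is subharmonic.

The number $1-|t|^2$ is the hyperbolic norm of $dt$, and $q(\xi)$ is linear in $\xi$. So $U$ descends to $B^\circ$. Near a point of $\Sigma$, the hyperbolic norm of $d\zeta/\zeta$ is comparable to $-\log|\zeta|$. By Lemma \ref{residue}, $U$ is bounded above. It therefore extends to a subharmonic function on the compact curve $B$, and is constant.

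Hence equality holds in \eqref{est}, for every $t$ and every choice of $\mu$. This means that $|\mu|=(1-|t|^2)^{-1}$ almost everywhere and that $\mu\eta_t=\bar\theta$ for a holomorphic form $\theta$. The meromorphic function $\theta/\eta_t$ has constant modulus, so it is locally constant. Thus $\mu$ is a constant multiple of $\bar q_t/|q_t|$.

By (T1), $\Phi$ parametrizes a Teichm\"uller disc. Let $q_t'$ be the differential on $F_t$ that generates this disc. We may take for $\mu$ a multiple of $\bar q_t'/|q_t'|$. Then $q_t/q_t'$ has constant argument, so it is constant. \qed

\ms

\ni{\bf Proof.} (of Theorem \ref{A}) The inequality and the equivalence of $(a)$ and $(b)$ follow from Lemma \ref{fibres} and the formula for $c_2(X)$ in Lemma \ref{nef}. Proposition \ref{teich} gives $(b)\Rightarrow(c)$, since $q_0$ is holomorphic and we may forget the marked points.

Assume $(c)$. Parametrize the Teichm\"uller disc by $\tau$ in the upper half plane $\bH$, with flat coordinate $x+\tau y$ on the fibre. By (T2) the monodromy is affine, so it preserves $(dx+\tau\,dy)^2/d\tau$. This is a nonzero section of $2K_{X/B}-f^*K_B$ over $B^\circ$. The area of the differential that it attaches to a cotangent vector is a constant times the hyperbolic norm of that vector. For $d\zeta/\zeta$ the area is thus $O(-\log|\zeta|)$.

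By the mean value inequality on the fibres, the coefficients of this differential are $O(-\log|\zeta|)$ near any smooth point of a singular fibre. They extend holomorphically there, and then over the nodes by Hartogs' theorem. Hence $P-f^*\Sigma$ is linearly equivalent to an effective divisor. Since $P$ is nef, we get $12\delta\ge4(g-1)s$, which gives $(a)$. \qed

\bs

\section{Square tilings and commensurability}\label{Sec5}

We keep the assumptions of {\bf 4.2}. Let $(F,q)$ be a smooth fibre with its flat structure, and let $\nu=(g-1)/3$. By Proposition \ref{teich} and (T2), $\pi_1(B^\circ)$ acts on $(F,q)$ by affine automorphisms. Their derivatives form the lattice that uniformizes $B^\circ$, so (T3) applies.

\ms

\ni{\bf 5.1} We first determine the flat structure.

\begin{lemm}\label{cyl}
In the direction of any saddle connection, $F$ is a union of $\nu$ cylinders, all with the same circumference and the same height. The stabilizer of this direction in $\pi_1(B^\circ)$ is generated by the affine map that twists each cylinder once and fixes their boundaries pointwise.
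\end{lemm}

\ni{\bf Proof.} By (T3), the stabilizer is generated by a loop around a point of $\Sigma$. Since $X$ is smooth, the monodromy of this loop is the product of single Dehn twists along the $\nu$ vanishing cycles. We compare a power of it with the product in (T3), in the mapping class group of $F\setminus S$. A multitwist determines its curves and exponents. So the cores of the cylinders are isotopic in $F\setminus S$ to the vanishing cycles, and each cylinder is twisted once.

A shear with parameter $\kappa>0$ twists a cylinder of circumference $c$ and height $l$ exactly $\kappa l/c$ times. Hence $c/l=\kappa$ for all the cylinders. The affine map in the statement therefore exists, and it is the monodromy by the uniqueness in (T2).

The ratios of the circumferences do not change under linear maps. So we may compute them on $F_\zeta$ with $q(d\zeta/\zeta)$ and let $\zeta\to0$. Each circumference is the absolute value of the period of $\sqrt{q(d\zeta/\zeta)}$ along a vanishing cycle. By Lemma \ref{residue}, it tends to $2\sqrt2\,\pi$. Hence the circumferences are equal, and so are the heights. \qed

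\begin{prop}\label{squares}
The number $k=6+12/m$ is an integer. After a linear change of the flat structure, the following hold.
\begin{enumerate}
\item[$(a)$] $F$ is tiled by $\nu k$ unit squares whose vertices are exactly the zeros of $q$. In particular, $2(m+2)$ corners meet at each vertex.
\item[$(b)$] In every rational direction, $F$ is a union of $\nu$ cylinders. The holonomy of each core is $k$ times a primitive vector of $\bZ^2$.
\end{enumerate}
\end{prop}

\ni{\bf Proof.} Let $\Lambda\subset\bR^2$ be the group generated by the holonomies of the saddle connections. By Lemma \ref{cyl}, every cylinder in every direction has the same area $A={\rm area}(F)/\nu$. Let $c\in\Lambda$ be the holonomy of a core. A saddle connection that is not parallel to $c$ crosses a whole number $r$ of the cylinders in the direction of $c$, and its holonomy $v$ satisfies $|\det(c,v)|=rA$. The value $r=1$ occurs, since each boundary of a cylinder contains a zero. Hence
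\begin{equation}\label{det}
\det(c,\Lambda)=A\bZ.
\end{equation}
Using two directions, we see that $\Lambda$ is a lattice. Normalize it to be $\bZ^2$. Then \eqref{det} shows that $A$ is an integer $k$, and that every $c$ is $k$ times a primitive vector.

The derivatives of affine automorphisms preserve $\Lambda$. So $\pi_1(B^\circ)$ is a subgroup of $\PSL_2(\bZ)$, and by comparing Euler characteristics its index is $6(\beta+s)$. In particular every rational direction is parabolic, which gives $(b)$. By Lemma \ref{cyl}, each of the $s$ cusps has width $k$. Therefore $sk=6(\beta+s)$, that is, $k=6+12/m$.

Develop the flat structure with one zero at the origin. All zeros then go to $\bZ^2$, and the transition maps lie in $\bZ^2\rtimes\{\pm1\}$. So $F$ is tiled by $\nu k$ unit squares, and the zeros are among the vertices. The total angle at the vertices is $2\pi\nu k$. The total angle at the zeros is $\frac{4(g-1)}{m}(m+2)\pi$, which is the same number. This proves $(a)$. \qed

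\ms

\ni{\bf 5.2} We now describe $\pi_1(X)$ inside a group that depends only on $m$. Let $\cT$ be the universal cover of $F$. By Proposition \ref{squares}, it is the simply connected surface tiled by unit squares with $2(m+2)$ squares at each vertex. So $\cT$, with its flat structure, depends only on $m$. Let $\cA$ be its group of orientation-preserving affine automorphisms. Their derivatives lie in $\PSL_2(\bZ)$.

Put $X^\circ=f^{-1}(B^\circ)$. By Proposition \ref{teich}, the universal cover of $X^\circ$ is $\bH\times\cT$, with holomorphic coordinates $(\tau,x+\tau y)$ away from the vertices. The group $\cA$ acts holomorphically on it, and $\Pi=\pi_1(X^\circ)$ is the subgroup of $\cA$ formed by all lifts of the monodromy maps. This subgroup has finite index. Indeed, its image in $\PSL_2(\bZ)$ has finite index. The kernel of the derivative acts on the set of squares with finite stabilizers, and its subgroup $\pi_1(F)$ has finitely many orbits.

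For a rational direction $\theta$ and a vertex $v$ of $\cT$, let $T_{\theta,v}$ be the lift fixing $v$ of the twist in Lemma \ref{cyl}. It is the unique affine map that fixes pointwise every ray from $v$ in the direction $\theta$, and whose derivative is the positive shear by $k$ in a basis of $\bZ^2$ adapted to $\theta$. Hence the subgroup $\Pi_0\subset\cA$ generated by all the $T_{\theta,v}$ depends only on $m$.

\begin{lemm}\label{kernel}
The kernel of $\Pi\to\pi_1(X)$ is $\Pi_0$.
\end{lemm}

\ni{\bf Proof.} The kernel is generated by the conjugates of the meridians of the components of the singular fibres. Each such component $C$ meets $S$, because $mS\cdot C=P\cdot C=2K\cdot C>0$. The intersection is transverse, as $S\to B$ is \'etale. So the meridians are the small loops in $S$ around the points over $\Sigma$.

The components of the preimage of $S$ in $\bH\times\cT$ are the discs $\bH\times\{v\}$. The small loops in question are thus the elements of $\Pi$ that fix a vertex $v$ and map to a generator of the stabilizer of a rational direction in $\pi_1(B^\circ)$. By Lemma \ref{cyl}, these are the elements $T_{\theta,v}^{\pm1}$. \qed

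\begin{prop}\label{comm}
Let $f_i:X_i\to B_i$, $i=1,2$, satisfy the conditions of Theorem \ref{A} with the same $m$. Then $X_1$ and $X_2$ have a common finite \'etale cover. If their square-tiled fibres are isomorphic, then $f_1$ and $f_2$ become isomorphic after finite \'etale base changes.
\end{prop}

\ni{\bf Proof.} Let $\Pi_1,\Pi_2\subset\cA$ be the two subgroups. Their intersection $\Pi'$ has finite index and contains $\Pi_0$. By Lemma \ref{kernel}, it defines finite \'etale covers $X_i'\to X_i$. Both $X_i'$ contain $(\bH\times\cT)/\Pi'$ as the complement of a divisor, and the two inclusions have the same kernel on fundamental groups. Near a point of either divisor, the map to the other surface therefore lifts to a bounded holomorphic map into $\bB^2$, and so extends. Hence $X_1'\cong X_2'$.

If the square-tiled fibres are isomorphic, we may identify their universal covers so that $\Pi_1$ and $\Pi_2$ contain the same subgroup $\pi_1(F)$. Then $\Pi'$ contains it too, and $X_i'\to X_i$ is pulled back from a cover of $B_i$. This cover is \'etale, because the image of $\Pi_0$ contains every loop around a puncture. \qed

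\ms

\ni{\bf Proof.} (of Theorem \ref{B}) By Proposition \ref{key}, $b\ge2$ and $m=s/(b-1)$ is a positive integer. It divides $12$ by Proposition \ref{squares}, and Proposition \ref{comm} gives the common cover. It remains to check Table \ref{Tab}.

A Bauer--Catanese fibration is semistable with $g=4$, $b=2$ and $s=3$. It satisfies $(b)$ by Lemma \ref{fibres}, and $m=3$.

The four surfaces of Livn\'e in the table are ball quotients \cite{Liv}. They satisfy $N(d-1)=6d$. Their fibrations over the modular curve of level $N$ are semistable, with $2g-2=N^2(d-1)$. Each singular fibre covers an $N$-gon and has $dN=(g-1)/3$ nodes, so $(b)$ holds. For this modular curve $6(2b-2+s)=Ns$, so $6+12/m=N$. \qed

\bs

\section{The case of $g=4$}\label{Sec6}

Until the end of {\bf 6.2} we assume that $f$ is semistable of genus four. By Lemma \ref{fibres}, Section \ref{Sec5} applies with $\nu=1$. So $F$ is tiled by $k\ge7$ squares and has a single cylinder in every rational direction.

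\ms

\ni{\bf 6.1} Let $Q=\bR^2/(2\bZ^2\rtimes\{\pm1\})$. This is a sphere made of two unit squares, with four corners of angle $\pi$.

\begin{lemm}\label{pillow}
The core of each cylinder separates $F$. There is a cover $F\to Q$ of degree $r=k/2$, which has local degree $m+2$ at every point over a corner and is unramified elsewhere. Moreover $(m,r)=(3,5)$ or $(1,9)$.
\end{lemm}

\ni{\bf Proof.} After a change of basis of $\bZ^2$, the cylinder is $(\bR/k\bZ)\times[0,1]$, and $F$ is obtained by gluing its unit boundary edges in pairs. Suppose that a top edge is glued to a bottom edge. The gluing is a translation, so a segment joining the two midpoints closes up to a geodesic that avoids the zeros. Its holonomy has the form $(j,1)$, which is primitive. This contradicts Proposition \ref{squares}. Hence top edges are glued to top edges, and the core separates.

Colour each vertex by the element of $(\bZ/2)^2$ that records its side of the vertical core and its side of the horizontal core. With a suitable origin, the colour of a developed vertex is its position modulo $2\bZ^2$. So the transition maps lie in $2\bZ^2\rtimes\{\pm1\}$, and we obtain the cover. Its degree is $r=k/2=3(m+2)/m$. This must be a multiple of the local degree $m+2$, so $m$ divides $3$. \qed

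\ms

Let $\alpha_1,\dots,\alpha_4$ be the monodromies around the corners, with $\alpha_1\alpha_2\alpha_3\alpha_4=1$. They are permutations of $r$ letters, all of whose cycles have length $m+2$.

A simple closed curve that separates the corners two by two is isotopic to a closed geodesic of $Q$. The holonomy of this geodesic is twice a primitive vector. By Proposition \ref{squares} its preimage is connected, so its monodromy is an $r$-cycle. In particular $\rho=\alpha_1\alpha_2$ is an $r$-cycle. Apply the braid moves that exchange the first two or the last two corners, and multiply the two middle entries of the resulting quadruple. We find that
\begin{equation}\label{star}
\alpha\,\rho^j\alpha'\rho^{-j}\ \text{ is an $r$-cycle for all }\alpha\in\{\alpha_1,\alpha_2\},\ \alpha'\in\{\alpha_3,\alpha_4\},\ j\in\bZ.
\end{equation}

\ms

\ni{\bf 6.2} Label the letters by $\bZ/r$ so that $\rho(i)=i+1$. The \emph{displacements} of a permutation $\alpha$ are the $r$ residues $\alpha(i)-i$. Let $D$ be the set of displacements of $\alpha_1$ and $\alpha_2$, and $D'$ the set of those of $\alpha_4^{-1}$ and $\alpha_3^{-1}$. Both pairs have product $\rho$. Replacing the quadruple by $(\alpha_4^{-1},\alpha_3^{-1},\alpha_2^{-1},\alpha_1^{-1})$ preserves \eqref{star} and exchanges $D$ and $D'$.

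\begin{lemm}\label{disp}
The map $e\mapsto1-e$ exchanges the displacements of the two members of each pair, counted with multiplicity. The sets $D$ and $D'$ are disjoint subsets of $\{2,\dots,r-1\}$.
\end{lemm}

\ni{\bf Proof.} The first claim holds because each pair has product $\rho$. No $\alpha_i$ has a fixed point, so $0$ is not a displacement, and then neither is $1$. Suppose that $\alpha$ and $\alpha'^{-1}$ share a displacement. Then $\alpha$ and $\rho^j\alpha'^{-1}\rho^{-j}$ agree at some letter for a suitable $j$. So $\alpha\rho^j\alpha'\rho^{-j}$ has a fixed point, contrary to \eqref{star}. \qed

\begin{lemm}\label{five}
If $r=5$, then the $\alpha_i$ are powers of $\rho$ and three of them are equal.
\end{lemm}

\ni{\bf Proof.} The orbits of $e\mapsto1-e$ on $\{2,3,4\}$ are $\{3\}$ and $\{2,4\}$. We may assume that $D=\{3\}$ and $D'=\{2,4\}$. Then $\alpha_1=\alpha_2=\rho^3$. The five displacements of $\alpha_3^{-1}$ lie in $\{2,4\}$ and sum to zero modulo $5$, so they are all equal. The same holds for $\alpha_4^{-1}$. Hence $\{\alpha_3,\alpha_4\}=\{\rho^3,\rho\}$. \qed

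\begin{lemm}\label{nine}
The case $r=9$ does not occur.
\end{lemm}

\ni{\bf Proof.} Each $\alpha_i$ is a product of three $3$-cycles. We view displacements as integers between $2$ and $8$, so that the involution of Lemma \ref{disp} is $e\mapsto10-e$. The displacements along a cycle form a triple with sum $9$ or $18$. The six triples of a pair have total sum $90$. So in each pair exactly two triples have sum $9$. The candidates are
$$\{2,2,5\},\qquad\{2,3,4\},\qquad\{3,3,3\}.$$

{\bf Step 1}: \emph{the sets $D$ and $D'$.} If one pair had the triple $\{2,3,4\}$, the other could only use the displacement $5$, which is impossible. Since $D$ and $D'$ are disjoint, we may assume that the first pair has $\{3,3,3\}$ twice and the second has $\{2,2,5\}$ twice. Then $D\subset\{3,4,6,7\}$, so each remaining triple of the first pair is $\{4,7,7\}$ or $\{6,6,6\}$. It follows that $D=\{3,4,6,7\}$ and $D'=\{2,5,8\}$.

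{\bf Step 2}: \emph{the first pair.} The number of displacements of $\alpha_2$ equal to $3$ is the number of displacements of $\alpha_1$ equal to $7$, which is even. So both triples $\{3,3,3\}$ belong to the same permutation $\alpha\in\{\alpha_1,\alpha_2\}$. These two cycles are residue classes modulo $3$, and the third cycle of $\alpha$ is the remaining class. Thus $\alpha$ is translation by $3$ on two residue classes and by $-3$ on the third.

{\bf Step 3}: \emph{the second pair.} The permutations $\alpha_3$ and $\alpha_4$ send each residue class $a\in\bZ/3$ to the class $a+1$. Every bijection of $\bZ/3$ is affine, so there are signs $\epsilon_a$ such that
$$\alpha_3(i+3)=\alpha_3(i)+3\epsilon_a\qquad\text{for } i\equiv a \bmod 3.$$
Their product is $1$, since $\alpha_3^3=1$.

Suppose that all three signs are $+1$. Then $\rho^3$ commutes with $\alpha_3$, hence with $\alpha_4=\alpha_3^{-1}\rho^{-1}$. It permutes the three cycles of each transitively and preserves displacements. The number of triples with sum $9$ in this pair would be divisible by three, but it is two. So the signs are not all $+1$.

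We can therefore choose signs $\chi_a$, exactly one of them negative, with $\chi_{a+1}=\epsilon_a\chi_a$. Let $\alpha''$ be translation by $3\chi_a$ on the class $a$. It has order three and commutes with $\alpha_3$, so $(\alpha''\alpha_3)^3=1$. By Step 2, $\alpha''=\rho^{-j}\alpha\rho^j$ for some $j$. This contradicts \eqref{star}. \qed

\ms

\ni{\bf 6.3} We can now finish the classification.

\ms

\ni{\bf Proof.} (of the Main Theorem) By Corollary \ref{ge4}, $g=4$. By Lemma \ref{fibres}, Proposition \ref{key} applies, so $\beta>0$.

We first exclude multiple fibres. The hyperbolic orbifold $B$ has a finite orbifold cover by a curve $B'$ without cone points. The normalization of $X\times_BB'$ is \'etale over $X$ and semistable over $B'$. It has the same value of $m=2s/\beta$, so $m=3$ by Lemmas \ref{pillow} and \ref{nine}. Hence $S\cdot F=4$ on $X$. The multiplicity of a fibre divides both $S\cdot F=4$ and $g-1=3$. So $f$ is semistable.

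Now $\beta=2b-2>0$ and $\delta=s=3(b-1)$. Lemma \ref{nef} gives $c_2(X)=15(b-1)$. The vanishing cycles are cores of cylinders, so they separate by Lemma \ref{pillow}. With Lemma \ref{fibres}, this proves (2).

By Lemma \ref{five}, $F\to Q$ is a cyclic cover of degree five, with exponents $(1,1,1,2)$ for a suitable generator and ordering of the corners. By Proposition \ref{teich}, every smooth fibre is obtained from it by a linear change of flat structure. Placing the branch point with exponent $2$ at infinity gives (1).

The translations by $\bZ^2$ permute the corners of $Q$ transitively. So the square-tiled surface $F$ is unique up to isomorphism. This applies to the Bauer--Catanese fibrations as well, and Proposition \ref{comm} gives (3). \qed

\bs

\section{Remarks on the other cases}\label{Sec7}

We have not constructed a fibration with $m=1$. By Lemma \ref{nine}, it would have genus at least seven. The value $k=18$ is the parameter of one of Livn\'e's lattices, see \cite{Pa}, and we expect the examples to come from its subgroups. By Theorem \ref{B}, they form at most one commensurability class.

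Our method depends on the equality $P\cdot H=0$ in Proposition \ref{key}. By Lemma \ref{fibres}, a reduced nodal fibre can be totally geodesic only if $g\equiv1\bmod3$, and for $g\ge7$ it need not be. So the argument does not decide the following.

\begin{ques}
Does some ball quotient carry a fibration of genus five or six?
\end{ques}

Finally, a smooth curve $C$ of genus two with $C^2=0$ on a ball quotient would prevent $2K$ from being very ample, since $2K\cdot C=4$. If $nC$ is a fibre, the fibration has genus $n+1$. The Main Theorem therefore excludes $n\le3$. We do not settle whether such a curve can exist.

\end{document}
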